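\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\pf}{\noindent{\sl Proof}.\ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Bloch waves in bubbly crystals without symmetry:\\ generic band edges and high-frequency homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the high-frequency homogenization of a bubbly crystal at the top of its sub-wavelength band. Ammari, Lee and Zhang treated a cubic lattice and a bubble with three mirror symmetries. We consider any lattice and prove that, for an open dense set of bubble shapes, the top of the band is nondegenerate and is attained at a single pair of opposite quasi-momenta. For these shapes we obtain an elliptic homogenized equation, an expansion of the Bloch waves and a norm-resolvent estimate. In the critical scaling the errors are quadratic in the period. Genericity cannot be dropped: every lattice admits a convex bubble with a singular effective tensor. Moreover, the maximum need not lie at a corner of the Brillouin zone, even for spheres. We also prove the spectral edge conjecture for two-phase crystals with fixed contrasts in density and bulk modulus: for a generic shape, every edge of every gap is simple and nondegenerate.
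\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} 35B27, 35P05, 35J05.

\noindent\textbf{Keywords.} bubble, sub-wavelength resonance, Bloch theory, homogenization, spectral edge conjecture, shape perturbation.

\section{Introduction}

The subject of this paper is the propagation of sound in a periodic array of gas bubbles. The Minnaert resonance of the bubbles opens a band gap at wavelengths much larger than the period $s$ \cite{AFLYZ}. Near the edge of this gap a Bloch wave oscillates on the scale $s$ under a slowly varying envelope. High-frequency homogenization \cite{CKP} seeks an equation for that envelope.

Ammari, Lee and Zhang \cite{ALZ} derived such an equation for the cubic lattice under three assumptions: the bubble is symmetric in the three coordinate planes, the two wave speeds agree, and the density contrast is proportional to $s^2$. They showed that the first band is maximal at the corner of the Brillouin zone, and that nearby Bloch waves have the form $e^{ik\cdot x}S(x/s)+O(s)$. Their effective tensor is shown to be positive semi-definite. They also conjectured that the maximum stays at the corner for general periodic arrangements with a similar symmetry.

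Under the same mirror symmetries, the maximum of the quasi-periodic capacity is now known to be unique and nondegenerate; see Ammari, Fu, Jing, Qiu and Uhlmann \cite{AFJQU}. That paper builds on work of Ammari, Du, Fu, Jing and Melcher, which we know through the account given there, and which includes analyticity of the capacity, nondegeneracy of the edge and band-edge homogenization for finite crystals. For a fixed periodic operator, Birman and Suslina \cite{BS} proved resolvent estimates near an internal edge, assuming that the edge is simple and nondegenerate.

Without symmetry, this assumption is the main difficulty. The spectral edge conjecture \cite[Conjecture 5.25]{Ku} predicts that it holds generically. For Schr\"odinger operators with generic potentials, simplicity is due to Klopp and Ralston \cite{KR}, and nondegeneracy was proved recently by Tao and Yang \cite{TY}. In a bubbly crystal there is no potential to vary. Only the interface can move, and its first variation detects just one quadratic expression in the boundary values of the wave.

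Our results go beyond these works in three respects.
\begin{enumerate}
\item[(i)] We homogenize on every lattice, for an open dense set $\G$ of shapes which contains those of \cite{ALZ} (Theorems \ref{generic} and \ref{main}). The two contrasts need only be small; they need not be related to each other or to $s$. The effective tensor is positive definite. In the scaling of \cite{ALZ}, a corrector lowers the error from $O(s)$ to $O(s^2)$, for Bloch waves and for the resolvent.
\item[(ii)] For any fixed contrasts different from $1$, small or not, we prove the spectral edge conjecture with the shape as the only parameter (Theorem \ref{generic}). Each edge is attained at a single pair $\pm\alpha$. In fact every critical point of a positive simple Bloch eigenvalue is nondegenerate.
\item[(iii)] On no lattice does $\G$ contain all shapes (Theorem \ref{brick}). The corner conjecture, read as a statement about mirror-symmetric lattices other than rectangular ones, is false (Proposition \ref{sphere}). For other periodic operators, edges away from the symmetry points were found in \cite{HKSW}.
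\end{enumerate}

Our approach is to differentiate an exceptional boundary identity repeatedly with respect to the shape, until it determines the phase of the wave. The underlying principle is Henry's \cite{He}: if such an identity persists, a pseudodifferential operator has finite rank, so its symbol vanishes. The comparison of edge states through their first variations is in the spirit of \cite{KR}. The use of two derivatives in the quasi-momentum, and the fact that $\p_\alpha u$ cannot be a multiple of $u$, also appear in \cite{TY}. The passage from the band function to the resolvent follows the spectral method of \cite{BS}.

Section \ref{s2} describes the crystal, and Section \ref{s3} collects facts on the capacity and on shape perturbations. Section \ref{s4} studies the first eigenvalue at high contrast. Generic bubbles are treated in Section \ref{s5} and exceptional ones in Section \ref{s6}. The homogenization theorem is proved in Section \ref{s7}.

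\section{Problem setup}\label{s2}

Let $\Lambda\subset\R^3$ be a lattice, $Y=\R^3/\Lambda$, and $\Lambda^*=\{\alpha:\alpha\cdot\Lambda\subset2\pi\mathbb Z\}$. Quasi-momenta are taken modulo $\Lambda^*$. We call $\alpha$ a \emph{half-period} if $2\alpha\in\Lambda^*$. A function is $\alpha$-quasi-periodic if $u(x+n)=e^{i\alpha\cdot n}u(x)$ for $n\in\Lambda$.

A \emph{bubble} is a bounded domain $D$ with smooth connected boundary such that the sets $\overline D+n$, $n\in\Lambda$, are pairwise disjoint. The complement $\Omega$ of their union is then connected. Let $\rho_b,\kappa_b$ be the density and bulk modulus in the bubbles, and $\rho,\kappa$ those outside. Put
\[
\delta=\frac{\rho_b}{\rho},\qquad \delta'=\frac{\kappa_b}{\kappa},\qquad \ve=\delta+\delta',\qquad v_b^2=\frac{\kappa_b}{\rho_b}.
\]
Let $a=b=1$ in the bubbles, and $a=\delta$, $b=\delta'$ in $\Omega$. In the crystal of period $s$, a wave of frequency $\omega$ solves $L_su=\omega^2u$, where
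\[
L_s=-v_b^2\,b(x/s)^{-1}\,\nabla\cdot a(x/s)\nabla
\]
is self-adjoint in $\mathcal H_s=L^2(\R^3,b(x/s)\,dx)$. Rescaling, with $\lambda=s^2\omega^2/v_b^2$, gives
\begin{equation}\tag{T}
-\nabla\cdot a\nabla u=\lambda bu\quad\text{in }\R^3 .
\end{equation}
Its $\alpha$-quasi-periodic eigenvalues are $\lambda_1(\alpha)\le\lambda_2(\alpha)\le\cdots$. They are even functions of $\alpha$. The regime of \cite{ALZ} is $\delta=\delta'=\text{const}\cdot s^2$.

\section{Preliminaries}\label{s3}

The high-contrast limit of (T) is the problem
\begin{equation}\tag{C}
u\in C(\R^3),\qquad \Delta u=0\text{ in }\Omega,\qquad u\text{ is constant on each }D+n .
\end{equation}
Let $V_\alpha$ be its $\alpha$-quasi-periodic solution equal to $1$ on $D$. The quasi-periodic capacity
\[
\Cp(\alpha)=\int_Y|\nabla V_\alpha|^2
\]
is the least energy of an $\alpha$-quasi-periodic function equal to $1$ on $D$. It is even, and positive for $\alpha\neq0$. The Poincar\'e inequality for functions vanishing on $D$ and the Lax--Milgram lemma show that $V_\alpha$ and $\Cp(\alpha)$ are real analytic at every $\alpha$. We define
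\[
\G=\{D:\ \Cp\text{ is maximal only at a pair }\pm\alpha_*,\text{ and }\nabla^2\Cp(\alpha_*)<0\}.
\]
The pair is a single point if $\alpha_*$ is a half-period.

We handle (T) and (C) together. On $\Gamma=\p D$, with outward normal $\nu$ and with $+$ denoting the exterior side, define $Jf=(y,p,q)$ by
\[
\begin{array}{llll}
y=f,& p=\nabla_\Gamma y,& q=\delta^{-1/2}\p_\nu f|_-&\text{for (T)},\\[2pt]
y=\p_\nu f|_+,& p=\nabla_\Gamma y,& q=0&\text{for (C)}.
\end{array}
\]
Holmgren's theorem and analyticity in each phase give the following.
\begin{quote}
(U) If $f$ solves (T) or (C), and $Jf=0$ on a nonempty open subset of $\Gamma$, then $f$ is constant.
\end{quote}

Suppose that $\Gamma$ moves with normal velocity $\psi$. By Hadamard's formulas \cite{He}, the derivative of $\Cp(\alpha)$ is $\int_\Gamma G\psi$, with $G$ computed from $u=V_\alpha$. The same formula gives the derivative of the Rayleigh quotient of (T) at an eigenfunction $u$ with $\int_Yb|u|^2=1$. Here
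\begin{equation}\label{had}
G=|y|^2\ \text{ for (C)},\qquad G=(1-\delta)(|p|^2+|q|^2)-\lambda(1-\delta')|y|^2\ \text{ for (T)}.
\end{equation}
In both cases $G=G(M_u)$ is a linear function of the symmetric matrix
\[
M_u=\re\,(Ju\otimes\overline{Ju}).
\]

Bubbles carry the $C^\infty$ topology. Those near a given $D_0$ are the domains $D_h$ bounded by $\{x+h(x)\nu(x):x\in\Gamma_0\}$, where $\Gamma_0=\p D_0$ and $h\in C^\infty(\Gamma_0)$ is small. A property is \emph{generic} if it fails only on a meagre set. Countably many such charts cover all bubbles, so we may work in one of them, and generic properties hold on dense sets.

Write $D_h=\Psi_h(D_0)$, where $\Psi_h-\mathrm{id}$ is a periodic extension of $h\nu$, linear in $h$. We allow $h\in C^{10}$ when differentiating. By elliptic regularity and analytic perturbation theory, the pull-backs by $\Psi_h$ of $V_\alpha$, and of local frames of the spectral subspace of an isolated group of eigenvalues, depend smoothly on $(\alpha,h)$ with values in piecewise $H^6_{\rm loc}$.

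\begin{lemma}\label{sard}
Let $Z$ be a finite-dimensional manifold and let $U\subset Z\times C^{10}(\Gamma_0)$ be open.
\begin{enumerate}
\item[(a)] Let $F:U\to\R^m$ be smooth. For generic $h$, the map $\p_zF$ is onto at every zero $(z,h)$ at which $\p_hF$ is onto.
\item[(b)] Let $\Phi:U\to C(\Gamma_0;\R)$ be smooth. For generic $h$, the map $\p_h\Phi$ has finite rank at every zero $(z,h)$.
\end{enumerate}
\end{lemma}

\pf (a) A point of $Z\times C^\infty$ where $\p_hF$ is onto has a closed neighborhood $K\times V$, with $K$ compact, near which $\p_hF$ is onto from a fixed $m$-dimensional space $W\subset C^\infty$. Countably many of these neighborhoods cover all such points. The set of $h\in V$ for which $F(\cdot,h)$ has a non-regular zero in $K$ is closed. By the parametric Sard theorem it meets every translate of $W$ in a null set. It is therefore nowhere dense.

(b) Apply (a) to the evaluations of $\Phi$ at $\dim Z+1$ points, chosen in all possible ways from a countable dense subset of $\Gamma_0$. For none of these maps can $\p_zF$ be onto. Hence the rank of $\p_h\Phi$ is at most $\dim Z$. \qed

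\section{The first Bloch eigenvalue at high contrast}\label{s4}

Let $c(\alpha)=\Cp(\alpha)/|D|$ and $\mu(\alpha)=\lambda_1(\alpha)/\delta$. The next lemma is a version of the asymptotics of \cite{AFLYZ} that is uniform in $\alpha$ and in the ratio $\delta/\delta'$.

\begin{lemma}\label{contrast}
Let $D$ be any bubble. For $\ve$ small, $\lambda_1(\alpha)$ is simple and has an eigenfunction $u_\alpha$ with mean value $1$ on $D$. Moreover,
\[
\|\mu-c\|_{C^4}\le C\ve,\qquad \|u_\alpha-V_\alpha\|_{L^\infty(\R^3)}\le C\ve,\qquad \lambda_2(\alpha)\ge\frac{\delta}{C\ve}.
\]
\end{lemma}

\pf If $u$ is quasi-periodic and $\int_Du=0$, the Poincar\'e inequalities on $D$ and on a large ball give
\[
\int_Yb|u|^2\le C\int_D|\nabla u|^2+C\delta'\int_Y|\nabla u|^2\le \frac{C\ve}{\delta}\int_Ya|\nabla u|^2 .
\]
The bound on $\lambda_2$ follows from the min--max principle.

Choose a smooth $\Theta:\R^3\to\R^3$ that vanishes near $\overline D$ and satisfies $\Theta(x+n)=\Theta(x)+n$. Write $u=e^{i\alpha\cdot\Theta}\phi$ with $\phi$ periodic, and put $\nabla_\alpha=\nabla+i\nabla(\alpha\cdot\Theta)$. Fix an extension operator $E:H^1(D)\to H^1(Y)$. We seek $\phi=E(1+\delta g)+w$, where $\int_Dg=0$ and $w=0$ on $D$. After division by $\delta$, equation (T) with $\lambda=\delta\mu$ becomes
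\[
\int_D\nabla g\cdot\nabla\bar\varphi+\int_{Y\setminus D}\nabla_\alpha\phi\cdot\overline{\nabla_\alpha\varphi}
=\mu\Big(\int_D\phi\bar\varphi+\delta'\int_{Y\setminus D}\phi\bar\varphi\Big),\qquad\varphi\in H^1(Y).
\]
At $\delta=\delta'=0$ this is an invertible triangular linear system for $(w,\mu,g)$. Test functions vanishing on $D$ determine $w$ and give $u=V_\alpha$. The test function $E1$ gives $\mu=c(\alpha)$. The remaining ones determine $g$ by a Neumann problem.

By the implicit function theorem and compactness in $\alpha$, there is a solution analytic in $(\alpha,\delta,\delta')$ for small $\ve$. Its eigenvalue is $O(\delta)$, so it is $\lambda_1$. This proves the first estimate.

Finally, $-\Delta g=\mu(1+\delta g)$ in $D$, with $\p_\nu g=\p_\nu u|_+$. Also $-\Delta u=\mu\delta'u$ in $\Omega$, with $u=1+\delta g$ on $\Gamma$. Elliptic estimates on one period give
\[
\|g\|_{H^2(D)}\le C(1+\|u\|_{H^2(Y\setminus\overline D)}),\qquad \|u\|_{H^2(Y\setminus\overline D)}\le C(1+\delta\|g\|_{H^2(D)}).
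\]
Both norms are thus bounded. The equations for $u-V_\alpha$ then show that it is $O(\ve)$ in $H^2$ of each phase, and hence in $L^\infty$. \qed

The following fact is known \cite{AFJQU}. We include a short proof, since it shows that $\G$ contains the bubbles of \cite{ALZ}.

\begin{prop}\label{symm}
Let $\Lambda=\mathbb Z^3$, and let $\overline D\subset(-\frac12,\frac12)^3$ be symmetric in the coordinate planes. Then $D\in\G$ and $\alpha_*=(\pi,\pi,\pi)$.
\end{prop}

\pf Let $S$ equal $1$ on $D$, vanish on the boundary of the cube, and be harmonic in between. By odd reflection, $S=V_{\alpha_*}$. Let $\varphi\ge0$ be a bump function at the center of the face $x_j=\frac12$, and let $\tilde\varphi$ be its mirror image in $x_j=0$. For $t\in\mathbb C$, the function $S+t(\varphi+e^{-i\alpha_j}\tilde\varphi)$ competes for $\Cp(\alpha)$. Its energy is
\[
\Cp(\alpha_*)+2m\re\big(t(1+e^{-i\alpha_j})\big)+C|t|^2,\qquad m=\int_{x_j=1/2}\varphi\,\p_jS,
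\]
and $m<0$ by Hopf's lemma. Minimizing in $t$ gives $\Cp(\alpha)\le\Cp(\alpha_*)-m^2C^{-1}|1+e^{i\alpha_j}|^2$ for each $j$. \qed

\section{The Bloch eigenvalues of a generic bubble}\label{s5}

In this section, whenever (T) is considered, $\delta\ne1$ and $\delta'\neq1$ are fixed positive numbers and $\lambda>0$.

A \emph{family} is a finite list of real functions $f_i$ on $\R^3$ whose pull-backs depend smoothly, as in Section \ref{s3}, on $(z,h)$ in an open subset of $Z\times C^{10}(\Gamma_0)$. For (C), we require that $f_i$ solve (C), with constants on the bubbles that do not depend on $h$. For (T), we require that $f_i$ and $a\p_\nu f_i$ be continuous across the interfaces.

Let $f_i'$ denote the derivative in $h$ at a fixed point of space. For (T), a pair $(z,h)$ with $h$ smooth is \emph{admissible} if two conditions hold. First, all the $f_i$ solve (T) with the same $\lambda$. Second, for every direction in $C^{10}$, the function $(a\Delta+\lambda b)f_i'$ is smooth up to the boundary in each phase. For (C), every pair with $h$ smooth is admissible.

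For (T) we use the real and imaginary parts of the following functions.
\begin{enumerate}
\item[(F1)] One or two vectors, each in the spectral subspace of an isolated group of eigenvalues. The parameter $z$ consists of their quasi-momenta and their coordinates in local frames.
\item[(F2)] The functions $u,\p_\xi u$, or $u,\p_\xi u,\p_\xi^2u$. Here $u$ is a normalized eigenfunction of a simple eigenvalue, $\p_\xi=\xi\cdot\nabla_\alpha$, and $z=(\alpha,\xi)$.
\end{enumerate}
Countably many families of these types contain all eigenfunctions for all shapes.

In (F1), a frame satisfies $-\nabla\cdot a\nabla e_l=b\sum_m\lambda_{lm}e_m$. Differentiating in $h$ shows that a pair is admissible when the groups reduce to one eigenvalue $\lambda$. In (F2), differentiating (T) in $\alpha$ and $h$ shows that a pair is admissible when $\p_\xi\lambda=0$, respectively when $\p_\xi\lambda=\p^2_\xi\lambda=0$. For (C) we use the same families with $u=V_\alpha$.

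A dot will denote the derivative along the motion of $\Gamma$ with normal velocity $\psi$. For a nonzero cotangent vector $\eta$ of $\Gamma$, put $e=\eta/|\eta|$.

\begin{lemma}\label{symbol}
Let $f$ belong to a family, at an admissible pair. The following statements hold for $\psi\in C^{10}$, modulo smooth functions.

For (C), $\dot y=N(y\psi)-Hy\psi$. Here $H$ is a smooth function and $N$ is a classical pseudodifferential operator with principal symbol $|\eta|$, both independent of $f$.

For (T), the variations $\dot y,\dot p,\dot q$ are classical pseudodifferential operators of orders $0,1,1$ applied to $\psi$. With $\beta=\frac{2\sqrt\delta}{\delta+1}$ and $\gamma=\frac{\delta-1}{\delta+1}$, their principal symbols are respectively
\begin{equation}\label{sym}
\beta q-i\gamma\,e\cdot p,\qquad |\eta|(\gamma\,e\cdot p+i\beta q)\,e,\qquad -|\eta|(\gamma q+i\beta\,e\cdot p).
\end{equation}
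\end{lemma}

\pf We use the standard description of the Dirichlet-to-Neumann map \cite{Ta}. If $(\Delta+\text{const})g$ is smooth up to $\Gamma$ on the side $\pm$, then $\p_\nu g=\mp N_\pm(g|_\Gamma)$ modulo $C^\infty$, where $N_\pm$ is classical with principal symbol $|\eta|$. Recall also that $\dot\nu=-\nabla_\Gamma\psi$.

For (C), we have $f'=-y\psi$ and $\nabla_\Gamma f=0$ on $\Gamma$. Also $\p_\nu^2f=-Hy$, where $H$ is the sum of the principal curvatures. The claim follows from $\dot y=\p_\nu f'+\psi\,\p^2_\nu f$.

For (T), put $a_+=\delta$, $a_-=1$ and $\sigma=a_\pm\p_\nu f|_\pm=\sqrt\delta\,q$. On each side $\dot y=f'_\pm+\sigma\psi/a_\pm$, so
\[
\dot\sigma=\mp N_\pm(a_\pm\dot y-\sigma\psi)-a_\pm\,p\cdot\nabla_\Gamma\psi+a_\pm\psi\,\p_\nu^2f|_\pm .
\]
Equating the two expressions gives an equation for $\dot y$ with the elliptic operator $a_+N_++a_-N_-$. Thus $\dot y$ has principal symbol $(2\sigma-i(\delta-1)e\cdot p)/(\delta+1)$, which is the first symbol in \eqref{sym}. Substituting it back gives the third. Multiplying it by $i\eta$ gives the second; we regard $p$ as a covector, and the variation of the metric of $\Gamma$ has order zero in $\psi$. \qed

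Given a family and a constant real symmetric matrix $(c_{ij})$, put
\[
M=\sum c_{ij}\,Jf_i\otimes Jf_j .
\]
Write $\av{y^2}=\sum c_{ij}y_iy_j$, $\av{qp}=\sum c_{ij}q_ip_j$, and so on, for its entries. The next lemma is the key step.

\begin{lemma}\label{rigid}
For generic $h$, the following hold at every admissible pair $(z,h)$.
\begin{enumerate}
\item[(a)] If $y_i\equiv0$ on $\Gamma$, then $Jf_i\equiv0$.
\item[(b)] If $G(M)\equiv0$ on $\Gamma$, then $M\equiv0$.
\end{enumerate}
\end{lemma}

\pf For (T), adjoin $\lambda$ to $z$ as an independent parameter. We apply Lemma \ref{sard}(b) to finitely many expressions $\Phi$, each polynomial in $\lambda$ and the $Jf_i$.

Consider an admissible zero of $\Phi$. A tangential motion of $\Gamma$ does not change $\Phi$ there, so we may take the motion to be normal. The map $\psi\mapsto\dot\Phi$ has finite rank and sends smooth functions to smooth functions. By density it sends all of $C^{10}$ into $C^\infty$. By Lemma \ref{symbol} it is a pseudodifferential operator modulo smooth functions. \emph{Its principal symbol must therefore vanish identically.} Otherwise, microlocal elliptic regularity would exclude one fixed covector from the wave front set of every $C^{10}$ function, which is absurd.

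(a) This is trivial for (C). For (T), take $\Phi=y_i$. Then $p_i=0$, and \eqref{sym} gives $q_i=0$.

(b) \emph{Problem (C).} Take $\Phi=\av{y^2}$. Since $\Phi\equiv0$,
\[
\dot\Phi=2\sum c_{ij}\,y_iN(y_j\psi)=-\sum c_{ij}\,[y_i,[y_j,N]]\psi .
\]
The double commutator has order $-1$. The principal symbol of $\dot\Phi$ is
\[
\sum c_{ij}\,(\nabla_\eta^2|\eta|)(p_i,p_j)=|\eta|^{-1}\av{|p|^2-(e\cdot p)^2}.
\]
As $\Gamma$ has dimension two, its vanishing for all $e$ gives $\av{p\otimes p}=0$. Also $2\av{yp}=\nabla_\Gamma\av{y^2}=0$. Hence $M=0$.

\emph{Problem (T).} Take first $\Phi_1=G(M)$. By \eqref{had} and \eqref{sym}, the symbol of $\dot\Phi_1$ is
\[
2(1-\delta)\gamma|\eta|\,\av{(e\cdot p)^2-q^2}.
\]
Hence $\av{p\otimes p}=\av{q^2}I$. The same pair is therefore a zero of
\[
\Phi_2=3(1-\delta)\av{q^2}-\lambda(1-\delta')\av{y^2}.
\]
The symbol of $\dot\Phi_2$ is $-6(1-\delta)|\eta|\big(\gamma\av{q^2}+i\beta\,e\cdot\av{qp}\big)$. So $\av{q^2}$, $\av{qp}$ and $\av{p\otimes p}$ vanish. Since $\lambda(1-\delta')\ne0$, the pair is also a zero of $\Phi_3=\av{y^2}$. The symbol of $\dot\Phi_3$, of order zero, is $2\big(\beta\av{yq}-i\gamma\,e\cdot\av{yp}\big)$. Thus $\av{yq}$ and $\av{yp}$ vanish too, and $M=0$. \qed

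We next recover a wave from its matrix $M_u$. A \emph{wave} means $V_\alpha$ with $\alpha\ne0$, or a Bloch eigenfunction of (T) with $\lambda>0$. Waves are nonconstant. By Lemma \ref{rigid}(a) and (U), for generic $h$ no wave has $y\equiv0$.

\begin{lemma}\label{phase}
Let $u$ be a wave with quasi-momentum $\alpha$ and $y\not\equiv0$.
\begin{enumerate}
\item[(a)] If $\tilde u$ is a wave (with the same $\lambda$) and $M_{\tilde u}=M_u$, then $\nabla\tilde u$ is a constant multiple of $\nabla u$ or of $\nabla\bar u$.
\item[(b)] Let $u$ depend smoothly on $\alpha$, let $\xi\ne0$, and for (T) let $\p_\xi\lambda=0$. If $\alpha$ is not a half-period, then $\p_\xi M_u\not\equiv0$. For any $\alpha$, the matrices $\p_\xi M_u$ and $\p_\xi^2M_u$ do not both vanish identically.
\end{enumerate}
\end{lemma}

\pf Where $y\ne0$, write $Ju=y\,(1,P+iR)$ with real vectors $P,R$. Then
\[
M_u=|y|^2\begin{pmatrix}1&P^T\\ P&P\otimes P+R\otimes R\end{pmatrix}.
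\]
So $|y|$, $P$ and $R\otimes R$ are smooth functions of $M_u$.

(a) We have $\tilde P=P$, and $\tilde R=\pm R$ at each point. One of the signs holds on a nonempty open set. After replacing $u$ by $\bar u$ if necessary, it is $+$. The tangential part of $P+iR$ is $\nabla_\Gamma y/y$, so $\tilde y/y$ is a constant $\theta$ on a small disk. There $J(\tilde u-\theta u)=0$, and (U) applies.

(b) Suppose that $\p_\xi M_u\equiv0$. Then $\p_\xi P=0$ and $\p_\xi(R\otimes R)=0$, so $\p_\xi R=0$ wherever $R\neq0$.

If $R=0$ on an open set, then $y$ has a constant phase $e^{i\vartheta}$ on a disk, and $J\im(e^{-i\vartheta}u)=0$ there. By (U), $e^{-i\vartheta}\nabla u$ is real, so $\alpha$ is a half-period. If $\p_\xi^2M_u\equiv0$ as well, then at the zeros of $R$ we have $0=\p_\xi^2(R\otimes R)=2\,\p_\xi R\otimes\p_\xi R$.

Thus, if either assertion fails, $\p_\xi(P+iR)=0$ on some disk. There $\p_\xi y/y$ is a constant $\theta$, and $J(\p_\xi u-\theta u)=0$. Since $\p_\xi u$ solves the same equation as $u$, (U) gives $\nabla\p_\xi u=\theta\nabla u$. But
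\[
(\p_\xi u)(x+n)=e^{i\alpha\cdot n}\big(\p_\xi u+i(\xi\cdot n)u\big)(x).
\]
Hence $(\xi\cdot n)\nabla u=0$ for all $n\in\Lambda$, a contradiction. \qed

\begin{theorem}\label{generic}
Let $\Lambda$ be any lattice.
\begin{enumerate}
\item[(a)] The set $\G$ is open and dense. For generic $D$, every nonzero critical point of $\Cp$ is nondegenerate.
\item[(b)] Fix positive $\delta\ne1$ and $\delta'\ne1$. For generic $D$, every critical point of a band function at which the eigenvalue is positive and simple is nondegenerate. Each endpoint of each bounded spectral gap is attained only at one pair $\pm\alpha$, where it is a simple eigenvalue with definite Hessian.
\end{enumerate}
\end{theorem}

\pf We discard the countably many meagre sets given by Lemma \ref{rigid} for the families above. Let $\ell(\alpha,h)$ denote $\Cp(\alpha)$ with $\alpha\ne0$, or a positive simple eigenvalue. Let $u$ be the corresponding wave, normalized as in \eqref{had}.

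\emph{Step 1: critical points that are not half-periods.} Apply Lemma \ref{sard}(a) to $F=\nabla_\alpha\ell$. For generic $h$, the map $\p_hF$ fails to be onto at any degenerate critical point. So there is $\xi\ne0$ with $\p_h\p_\xi\ell=0$. By Hadamard's formula and $\p_\xi\ell=0$, this says $G(\p_\xi M_u)\equiv0$. Lemma \ref{rigid} gives $\p_\xi M_u\equiv0$, contrary to Lemma \ref{phase}(b).

\emph{Step 2: half-periods.} Fix a half-period $\alpha$. Complex conjugation shows that $\ell$ and $M_u$ are even about $\alpha$. Thus $\p_\xi\ell=0$ and $\p_\xi M_u=0$ for all $\xi$ and $h$. Apply Lemma \ref{sard}(a) to $F(\xi,h)=\p_\xi^2\ell(\alpha,h)$, with $\xi$ on the unit sphere. A null vector of the Hessian is both a zero and a critical point of $F(\cdot,h)$. For generic $h$ this forces $\p_hF=0$, that is, $G(\p_\xi^2M_u)\equiv0$. Lemmas \ref{rigid} and \ref{phase}(b) again give a contradiction.

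\emph{Step 3: all waves at an edge have the same $G$.} Let $\mathcal E(h)=\max_\alpha\Cp(\alpha)$. For (T), let $\mathcal E(h)=\max_\alpha\lambda_j(\alpha)$, on the open set of shapes for which a gap follows the $j$th band. The other endpoint of the gap is treated in the same way. By the variational principles, $\mathcal E$ is locally Lipschitz along every line of shapes.

Let $u$ be a normalized wave at the edge, with quasi-momentum $\alpha$, and fix a direction $h_1$. For (C), let $r(t)$ be the value of $\Cp(\alpha)$ for the shape $h+th_1$. For (T), transport $u$ to that shape, project it onto the group of eigenvalues issuing from $\mathcal E(h)$, and let $r(t)$ be the Rayleigh quotient of the projection. In both cases
\[
r(t)\le\mathcal E(h+th_1),\qquad r(0)=\mathcal E(h),\qquad r'(0)=\int_\Gamma G(M_u)\psi,
\]
where $\psi$ is the normal velocity. If $t\mapsto\mathcal E(h+th_1)$ is differentiable at $0$, its derivative equals $r'(0)$, which is then independent of $u$.

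Consider the shapes having two normalized edge waves whose values of $r'(0)$ differ by at least $1/m$. This set is relatively closed, by compactness of normalized waves. It has empty interior, because a Lipschitz function on a line is differentiable almost everywhere. Now let $m$ run over the positive integers and $h_1$ over a countable dense set. For generic $h$ we obtain $G(M_u-M_{\tilde u})\equiv0$ for any two normalized edge waves $u,\tilde u$.

\emph{Step 4: conclusion.} By Lemmas \ref{rigid} and \ref{phase}(a), $\nabla\tilde u$ is a multiple of $\nabla u$ or of $\nabla\bar u$. So the edge is attained only at $\pm\alpha$. For (T), the equation then gives $\tilde u\in\mathbb Cu\cup\mathbb C\bar u$. A complex vector space contained in two lines has dimension at most one, so the eigenvalue is simple. Steps 1 and 2 now show that the Hessian is definite.

It remains to see that $\G$ is open. A small $C^2$ perturbation of $\Cp$ has exactly one critical point near each of $\pm\alpha_*$. These points are nondegenerate, and by evenness they are opposite and are the global maxima. \qed

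\begin{remark}
Part (b) verifies the spectral hypotheses of \cite{BS} at every gap of a generic two-phase crystal. The remaining sections concern the high-contrast regime, in which the operator varies with $s$.
\end{remark}

\section{The first Bloch eigenvalue of exceptional bubbles}\label{s6}

Our examples use nearly touching bubbles, whose capacity is close to that of a discrete network. Given a basis $n_1,n_2,n_3$ of $\Lambda$, put $\theta_j=\alpha\cdot n_j$ and
\begin{align*}
F_g(\theta)&=\sum_{j=1}^3|1-e^{i\theta_j}|^2+g\,|1-e^{i(\theta_1+\theta_2)}|^2\\
&=\text{const}-g\,|g^{-1}+e^{i\theta_1}+e^{-i\theta_2}|^2-|1+e^{i\theta_3}|^2 .
\end{align*}
The function $F_{1/2}$ is maximal only at $\theta^0=(\pi,\pi,\pi)$. For $g>\frac12$, the maximizers are $\pm(\theta_g,\theta_g,\pi)$, where $\cos\theta_g=-1/(2g)$.

\begin{theorem}\label{brick}
Every lattice admits a convex bubble for which $\Cp$ has a unique maximum and the Hessian there is singular. It also admits a nonempty open set of bubbles for which no maximizer of $\Cp$ is a half-period.
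\end{theorem}

\pf Choose linear coordinates $X_j$ in which $n_1=(\frac12,1,0)$, $n_2=(\frac12,-1,0)$ and $n_3=(0,0,1)$. The translates of the unit $X$-cube tile space like a brick wall. The cube shares a full face with its neighbors $\pm(n_1+n_2)$ and $\pm n_3$, and half a face with $\pm n_1$ and $\pm n_2$.

For $g\in[\frac14,1]$ and small $t>0$, set
\[
(w_1,w_2,w_3)=(g,2,1),\qquad d_j=t\,|Y|\,|\nabla X_j|^2/w_j,\qquad \mathcal P=\{|X_j|<(1-d_j)/2\}.
\]
Let $D_{t,g}=\{\sum_j(2X_j/(1-d_j))^{2m}<1\}$, with the integer $m=m(t)$ so large that $(1-t^2)\mathcal P\subset D_{t,g}\subset\mathcal P$. We claim that, uniformly in $g$,
\begin{equation}\label{net}
t\Cp\to F_g\quad\text{in }C^6\text{ as }t\to0 .
\end{equation}

Let $\varphi=\prod_j\varphi_j(X_j)$, where $\varphi_j$ equals $1$ for $|X_j|\le(1-d_j)/2$ and decreases linearly to $0$ at $|X_j|=(1+d_j)/2$. The function
\[
U_\alpha=\sum_ne^{i\alpha\cdot n}\varphi(\cdot-n)
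\]
competes for $\Cp(\alpha)$. Outside an $O(t)$-neighborhood of the edges of the tiling, it is affine in each slab between two boxes. A slab normal to $\nabla X_j$ with $X$-area $\mathcal A$ contributes $\mathcal Aw_j/t+O(1)$ times the squared jump across it. The neighborhood of the edges has volume $O(t^2)$ per cell and contributes $O(1)$. Hence $t\Cp\le F_g+O(t)$. The Cauchy--Schwarz inequality on the normal segments joining the translates of $(1-t^2)\mathcal P$, away from the edges, gives $t\Cp\ge F_g-O(t)$.

To pass to derivatives, let $\alpha$ be complex and bounded, and put
\[
\mathfrak b_\alpha(f_1,f_2)=\int_Y(\nabla+i\alpha)f_1\cdot(\nabla-i\alpha)f_2 .
\]
Then $\re\mathfrak b_\alpha(w,\bar w)=\int|(\nabla+i\re\alpha)w|^2-|\im\alpha|^2|w|^2$. All the $D_{t,g}$ contain a fixed ball. So for $|\im\alpha|$ below a fixed constant, this form is uniformly coercive on periodic functions $w$ vanishing on $D_{t,g}$.

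Put $\phi_\alpha=e^{-i\alpha\cdot x}U_\alpha$, so that $\|\phi_\alpha\|_{H^1(Y)}^2=O(1/t)$. Among the functions $w$ above, let $w_\alpha$ solve $\mathfrak b_\alpha(\phi_\alpha+w_\alpha,w)=0$ for all $w$. Then $\mathfrak b_\alpha(\phi_\alpha+w_\alpha,\phi_{-\alpha})$ is a holomorphic extension of $\Cp$ of size $O(1/t)$. Montel's theorem gives \eqref{net}.

Taking $g=\frac34$ and $t$ small proves the second assertion, since the property in question is open.

For the first, note that the quadratic part of $F_g(\theta^0+\tau)$ is $g(\tau_1+\tau_2)^2-|\tau|^2$. Its largest eigenvalue is $2g-1$. By \eqref{net} and continuity in $g$, there are $g_t\to\frac12$ such that the largest eigenvalue of the Hessian of $f_t=t\Cp$ at $\theta^0$ is zero. By evenness,
\[
f_t(\theta^0)-f_t(\theta^0+\tau)=q_{2,t}(\tau)+q_{4,t}(\tau)+O(|\tau|^6)
\]
uniformly in $t$, with a quadratic form $q_{2,t}\ge0$ and a quartic form $q_{4,t}$. These forms converge to those of $F_{1/2}$. The limiting quadratic form vanishes only on the line $\tau=(r,r,0)$, where the limiting quartic form equals $r^4/2$.

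Thus $q_{4,t}\ge|\tau|^4/C$ in a fixed cone around this line, and $q_{2,t}\ge|\tau|^2/C$ outside it. It follows that $\theta^0$ is the only maximizer of $f_t$ in a fixed neighborhood. By \eqref{net} it is the only global maximizer for small $t$. \qed

\begin{prop}\label{sphere}
There are a lattice invariant under the three coordinate reflections and a spherical bubble such that, for all small $\ve$, the maximum of $\lambda_1$ is not attained at a corner of the Brillouin zone.
\end{prop}

\pf Let $D$ be the ball of diameter $1$ centered at the origin. Take $n_1=(l_1,l_2,0)$, $n_2=(l_1,-l_2,0)$ and $n_3=(0,0,1+t)$, where $|n_1|=1+t$ and $2l_1=1+t^{3/4}$. The bubble is at distance $t$ from its neighbors $\pm n_j$, and at distance $t^{3/4}$ from $\pm(n_1+n_2)$. All other distances are bounded below.

We use the classical neck estimate \cite{Ke}. Two balls at distance $d$ are separated by a neck of width $W(x')=d+2|x'|^2+O(|x'|^4)$, $x'\in\R^2$, $|x'|<\frac18$. For a unit jump, the energy in the neck is at least $\int dx'/W=\frac\pi2\log\frac1d+O(1)$. Linear interpolation across the neck attains this up to $C\int|x'|^2/W\,dx'=O(1)$, and it extends outside the necks with bounded gradient. Therefore
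\[
\Cp=\tfrac\pi2\log\tfrac1t\;F_{3/4}+O(1),
\]
and the maximizers approach $\pm(\theta_{3/4},\theta_{3/4},\pi)$, with $\cos\theta_{3/4}=-\frac23$.

On the other hand, the lattice tends to a hexagonal one, so the corners of its Brillouin zone approach $\theta=\pm(\frac{2\pi}3,\frac{2\pi}3,\pi)$. Fix $t$ small and apply Lemma \ref{contrast}. \qed

\begin{remark}
Without symmetry, the maximum can also leave the corner when $\Lambda=\mathbb Z^3$ and $D$ lies inside the unit cube. Let $\mathcal P=\{x_1=x_2,\ |x_1|\le\frac12,\ |x_3|\le\frac14\}$. Let $D$ contain $(1-t)\mathcal P$ and lie within distance $t/4$ of it. One fixed antiperiodic function equals $1$ near $\mathcal P$, so $\Cp(\pi,\pi,\pi)\le C$. In contrast, $V_{(\pi,0,0)}$ takes both values $\pm1$ on every horizontal circle about the line $x_1=x_2=\frac12$ with radius in $(t,\frac14)$ and $|x_3|<\frac18$. Hence $\Cp(\pi,0,0)\ge C^{-1}\log\frac1t$.
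\end{remark}

\section{Homogenization of the Bloch eigenfunction and the resolvent}\label{s7}

Let $D\in\G$. Define a positive definite matrix $A$ and a cubic form $Q$ by
\[
c(\alpha_*)-c(\alpha_*+\tau)=A\tau\cdot\tau+Q(\tau)+O(|\tau|^4).
\]
If $\alpha_*$ is a half-period, then $Q=0$.

By Lemma \ref{contrast}, for small $\ve$ the function $\mu$ is maximal exactly at two opposite points $\pm\alpha_\ve$, with $\alpha_\ve=\alpha_*+O(\ve)$. By evenness, $\alpha_\ve=\alpha_*$ if $\alpha_*$ is a half-period. Moreover,
\begin{equation}\label{quad}
\mu(\alpha_\ve)-\mu(\alpha)\ge C^{-1}\operatorname{dist}(\alpha,\{\pm\alpha_\ve\})^2 .
\end{equation}
The bound on $\lambda_2$ shows that a gap opens at the critical frequency $\omega_*$ given by
\[
\omega_*^2=v_b^2\,\delta\,s^{-2}\mu(\alpha_\ve)=v_b^2\,\delta\,s^{-2}\big(c(\alpha_*)+O(\ve)\big).
\]

The microscopic field and its corrector are
\[
S=V_{\alpha_\ve},\qquad \chi=-i\,\nabla_\alpha V_\alpha\big|_{\alpha=\alpha_\ve}-xS ,
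\]
where $\nabla_\alpha$ is the gradient in $\alpha$. Both are $\alpha_\ve$-quasi-periodic.

Fix $r>0$ so small that the balls of radius $r$ about $\pm\alpha_\ve$ are embedded in $\R^3/\Lambda^*$, and are disjoint unless they coincide. Let $\Pi$ be the Fourier projection onto $|k|\le r/s$. Define $T:L^2(\R^3)\to\mathcal H_s$ and the effective resolvent $\mathcal R(\zeta)$ by
\begin{align*}
TF&=(|Y|/|D|)^{1/2}\big(S(x/s)+s\,\chi(x/s)\cdot\nabla\big)\Pi F,\\
\mathcal R(\zeta)&=T\big[(\zeta-\nabla\cdot A\nabla)^{-1}-s\,Q(-i\nabla)(\zeta-\nabla\cdot A\nabla)^{-2}\big]T^*.
\end{align*}
If $\alpha_*$ is not a half-period, we add to $\mathcal R(\zeta)$ the operator built in the same way from $-\alpha_*$ and $-\alpha_\ve$. There are then two uncoupled envelopes. By Theorems \ref{generic} and \ref{brick}, this case occurs for a nonempty open set of bubbles on every lattice.

We can now state the main result.

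\begin{theorem}\label{main}
Let $\Lambda$ be any lattice and let $D$ belong to the open dense set $\G$. Let $\mathcal K\subset\mathbb C\setminus(-\infty,0]$ be compact. There are $\ve_0,C>0$, depending only on $\Lambda$, $D$ and $\mathcal K$, such that the following hold whenever $\delta+\delta'=\ve\le\ve_0$ and $0<s\le1$.
\begin{enumerate}
\item[(i)] For $|k|\le r/s$, the first Bloch wave $u(x)=u_{\alpha_\ve+sk}(x/s)$ of $L_s$ and its frequency $\omega$ satisfy
\begin{gather}
\sup_{x\in\R^3}\big|u(x)-e^{ik\cdot x}(S+is\,k\cdot\chi)(x/s)\big|\le C(s^2|k|^2+\ve),\label{wave}\\
\Big|\frac{\omega_*^2-\omega^2}{v_b^2\delta}-Ak\cdot k-sQ(k)\Big|\le C(\ve|k|^2+s^2|k|^4).\label{disp}
\end{gather}
\item[(ii)] For $\omega^2=\omega_*^2+v_b^2\delta\zeta$ with $\zeta\in\mathcal K$,
\[
\big\|v_b^2\delta\,(\omega^2-L_s)^{-1}-\mathcal R(\zeta)\big\|_{\mathcal H_s\to\mathcal H_s}\le C(s^2+\ve).
\]
\end{enumerate}
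\end{theorem}

\pf (i) The function $e^{-i\tau\cdot x}V_{\alpha_\ve+\tau}$ is $\alpha_\ve$-quasi-periodic and analytic in $\tau$. It therefore equals $S+i\tau\cdot\chi+O(|\tau|^2)$ uniformly on $\R^3$. Taking $\tau=sk$ and using Lemma \ref{contrast} gives \eqref{wave}.

The quotient in \eqref{disp} is
\[
m(k)=s^{-2}\big(\mu(\alpha_\ve)-\mu(\alpha_\ve+sk)\big).
\]
The gradient of $\mu$ vanishes at $\alpha_\ve$. Its second and third derivatives there differ by $O(\ve)$ from those of $c$ at $\alpha_*$. Taylor's formula gives \eqref{disp}.

(ii) After rescaling and the Floquet transform, both operators act fiberwise on $L^2(Y,b\,dx)$. On the $j$th band, the first operator is multiplication by
\[
\big(\zeta+s^{-2}(\mu(\alpha_\ve)-\lambda_j(\alpha)/\delta)\big)^{-1}.
\]
For $j\ge2$ this is $O(\ve s^2)$, by Lemma \ref{contrast}. For $j=1$ and $\alpha$ outside the balls of radius $r$ about $\pm\alpha_\ve$, it is $O(s^2)$ by \eqref{quad}. The fiber of $\mathcal R(\zeta)$ vanishes outside these balls.

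It remains to treat the first band at $\alpha=\alpha_\ve+sk$, $|k|\le r/s$; the other ball is symmetric. The two fibers to be compared are
\[
(\zeta+m(k))^{-1}(\cdot,\hat u)\hat u\qquad\text{and}\qquad R(k)\,(\cdot,\hat U)\hat U .
\]
Here $\hat u$ is $u_\alpha$ normalized in $L^2(Y,b\,dx)$, and
\[
\hat U=|D|^{-1/2}e^{isk\cdot x}(S+is\,k\cdot\chi),\qquad R(k)=\frac1{\zeta+Ak\cdot k}-\frac{sQ(k)}{(\zeta+Ak\cdot k)^2}.
\]
Since $\int_Yb|u_\alpha|^2=|D|+O(\ve)$, estimate \eqref{wave} gives $\|\hat u-\hat U\|\le C(s^2|k|^2+\ve)$.

By \eqref{quad}, both $|\zeta+m(k)|$ and $|\zeta+Ak\cdot k|$ are at least $(1+|k|^2)/C$. In particular $|R(k)|\le C/(1+|k|^2)$, so replacing $\hat U$ by $\hat u$ costs $O(s^2+\ve)$. Finally, put $d=m(k)-Ak\cdot k$. Then
\[
\frac1{\zeta+m}-R=-\frac{d-sQ}{(\zeta+Ak\cdot k)^2}+\frac{d^2}{(\zeta+Ak\cdot k)^2(\zeta+m)} .
\]
By \eqref{disp}, $|d-sQ|\le C(\ve|k|^2+s^2|k|^4)$ and $|d|\le C(\ve|k|^2+s|k|^3)$. Both terms are therefore $O(s^2+\ve)$. \qed

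By \eqref{quad}, for small $s$ every Bloch wave with $0\le\omega_*^2-\omega^2=O(v_b^2\delta)$ is, up to a constant factor and complex conjugation, one of those in (i) with $k=O(1)$. To leading order its envelope solves the elliptic homogenized equation
\[
v_b^2\,\nabla\cdot A\nabla F+\frac{\omega_*^2-\omega^2}{\delta}\,F=0 .
\]
In the setting of \cite{ALZ}, Proposition \ref{symm} applies and $v_b^2A$ is the tensor $(\lambda_{ij})$ of that paper. There $\ve=O(s^2)$, so for bounded $k$ all the errors in Theorem \ref{main} are $O(s^2)$. The corrector is necessary for this: $\chi=-x$ on $D$, so for fixed $k\ne0$ the error without it is exactly of order $s$.

Theorem \ref{brick} shows that the hypothesis $D\in\G$ cannot be deleted, since $A$ may be singular. We do not characterize the exceptional bubbles, nor derive the higher-order envelope equations that they may require. As in \cite{ALZ}, the crystal fills the whole space and has one bubble per cell.

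\begin{thebibliography}{99}
\bibitem{AFLYZ} H. Ammari, B. Fitzpatrick, H. Lee, S. Yu and H. Zhang, Subwavelength phononic bandgap opening in bubbly media, J. Differential Equations 263 (2017), 5610--5629.
\bibitem{AFJQU} H. Ammari, X. Fu, W. Jing, J. Qiu and A. Uhlmann, Anderson localisation in infinite and finite resonator crystals with long-range interactions, arXiv:2611.03286.
\bibitem{ALZ} H. Ammari, H. Lee and H. Zhang, Bloch waves in bubbly crystal near the first band gap: a high-frequency homogenization approach, arXiv:1708.07955.
\bibitem{BS} M. Sh. Birman and T. A. Suslina, Homogenization of a multidimensional periodic elliptic operator in a neighborhood of the edge of an internal gap, J. Math. Sci. 136 (2006), 3682--3690.
\bibitem{CKP} R. V. Craster, J. Kaplunov and A. V. Pichugin, High-frequency homogenization for periodic media, Proc. R. Soc. A 466 (2010), 2341--2362.
\bibitem{HKSW} J. M. Harrison, P. Kuchment, A. Sobolev and B. Winn, On occurrence of spectral edges for periodic operators inside the Brillouin zone, J. Phys. A 40 (2007), 7597--7618.
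\bibitem{He} D. Henry, Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations, Cambridge University Press, 2005.
\bibitem{Ke} J. B. Keller, Conductivity of a medium containing a dense array of perfectly conducting spheres or cylinders or nonconducting cylinders, J. Appl. Phys. 34 (1963), 991--993.
\bibitem{KR} F. Klopp and J. Ralston, Endpoints of the spectrum of periodic operators are generically simple, Methods Appl. Anal. 7 (2000), 459--463.
\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. 53 (2016), 343--414.
\bibitem{TY} Z. Tao and M. Yang, Band edges of periodic Schr\"odinger operators are generically isolated and nondegenerate, arXiv:2608.30189.
\bibitem{Ta} M. E. Taylor, Partial Differential Equations II, Springer, 1996, Chapter 7.
\end{thebibliography}

\end{document}
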